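\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\OV}{\mathrm{OV}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\title[Large mass monopoles and Einstein manifolds]{Large mass Kaluza--Klein monopoles and fundamental groups of Einstein manifolds}
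\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental groups of closed Einstein manifolds of positive scalar curvature are not uniformly almost abelian. For every large $k$, a nilpotent group of order $k^3$ with no abelian subgroup of index less than $k$ is the fundamental group of such a manifold in dimension $7$, and in every dimension $n\geqslant9$. The same groups occur for metrics of positive Ricci curvature in dimension $5$. The earlier examples, due to Bru\`e, Naber and Semola, have dimension at least $9$ and satisfy only a lower Ricci bound.

The main step is the construction of positive Einstein $4$-manifolds whose isometry group is one-dimensional. They consist of Kaluza--Klein monopoles and antimonopoles of large mass, placed along the two components of a Hopf link in $S^3$. As the mass grows they collapse to a $3$-dimensional space, and their curvature concentrates on the link.
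\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X^n,g)$ be a closed Riemannian manifold. It is called a \emph{positive Einstein manifold} if
\begin{equation}\label{eq:einstein}
\Ric(g)=\lambda g,\qquad \lambda>0.
\end{equation}
By Myers' theorem $\pi_1(X)$ is then finite. Kapovitch and Wilking \cite{KW} proved that, whenever $\Ric\geqslant0$, the group $\pi_1(X)$ has a nilpotent subgroup whose index is bounded in terms of $n$. They asked whether ``nilpotent'' can be replaced by ``abelian''. This had been conjectured for nonnegative sectional curvature by Fukaya and Yamaguchi \cite{FY}, and was later conjectured for nonnegative Ricci curvature by Pan and Rong \cite{PR}.

Bru\`e, Naber and Semola \cite{BNS} gave a negative answer, with examples of positive Ricci curvature in dimension $9$. They construct $4$-manifolds with isometric actions of finite Heisenberg groups, and make the actions free by passing to frame bundles. Their method exploits the flexibility of the inequality $\Ric>0$, which \eqref{eq:einstein} does not have. On the other hand, the bound does hold for space forms, by Jordan's theorem, and for links of klt singularities \cite{BFMS}, which supply a large share of the known Einstein manifolds. As far as we know, the following has remained open.

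\begin{question}
Does the fundamental group of a positive Einstein $n$-manifold have an abelian subgroup of index at most $C(n)$? Is this true for positive Ricci curvature when $n<9$?
\end{question}

We draw on an analogy with the description of large mass monopoles given by Fadel and Oliveira \cite{FO}. They consider $\mathrm{SU}(2)$ monopoles of fixed charge on a $3$-manifold and let the mass tend to infinity. The energy then concentrates exactly where the zeros of the Higgs field accumulate. Over each such point lies a cluster of Euclidean monopoles, which separate from one another at the scale set by the mass. Away from the clusters the fields are abelian, and a cluster is seen from outside through its flux.

A $4$-dimensional metric with a circle symmetry is a similar object on the $3$-dimensional orbit space. The Killing field plays the role of the Higgs field, and the inverse length of its orbits that of the mass. The basic monopole is the Taub--NUT metric \cite{GP,Sor}. Our idea is to glue together these Kaluza--Klein monopoles, with the charge $N$ growing like the mass, so that the flux survives in the limit. We put $N$ monopoles on one circle of a Hopf link and $N$ antimonopoles on the other. Their flux through the tori between the circles turns the commuting rotations of $S^3$ into a Heisenberg group. The same symmetry reduces the field outside the clusters to an ODE, which we solve. No theorem of \cite{FO} is used, but its division into bubbles, abelian region and flux has a counterpart in the ansatz.

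To state the results, set
\[
G_k:=\big\langle\,\tau_1,\tau_2\ \big|\ \tau_1^k=\tau_2^k=[\tau_1,\tau_2],\ \ \tau_1^{k^2}=1\,\big\rangle .
\]
This is a central extension of $\Z_k\times\Z_k$ by $\Z_k$ with nondegenerate commutator pairing. Hence each of its abelian subgroups has index at least $k$.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $k$ the following hold.
\begin{enumerate}
\item[(a)] For $n=7$ and for every $n\geqslant9$, there is a closed positive Einstein $n$-manifold with fundamental group $G_k$.
\item[(b)] There is a closed $5$-manifold of positive Ricci curvature with fundamental group $G_k$.
\end{enumerate}
In particular, both parts of the Question have a negative answer.
\end{theorem}

Theorem \ref{thm:main} is deduced from a result in dimension four. Let $\Sigma_\pm\subset S^3$ be the components of the Hopf link, and $\delta_{\Sigma_\pm}$ their rotation invariant probability measures. We normalize $|\Rm|$ so that $\int|\Rm|^2=8\pi^2\chi$ on closed Einstein $4$-manifolds.

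\begin{theorem}\label{thm:four}
There is $\lambda>0$ such that, for every sufficiently large even $N$, the manifold $M_N=\#_{N-1}(S^2\times S^2)$ has a metric $g_N$ with $\Ric(g_N)=\lambda g_N$ and the following properties.
\begin{enumerate}
\item[(a)] The identity component of its isometry group is a circle, with orbit map $\pi\colon M_N\to S^3$. The circle acts freely away from $2N$ fixed points, $N$ of which are equally spaced on each of $\Sigma_\pm$.
\item[(b)] The orbits have length $O(N^{-1})$, and the quotient metrics converge in $C^2_{\mathrm{loc}}$ to a smooth metric on $S^3\setminus(\Sigma_-\cup\Sigma_+)$.
\item[(c)] Centred at any fixed point, the metrics $(N^2\log N)\,g_N$ converge to a Taub--NUT metric. Moreover,
\[
N^{-1}\pi_*\big(|\Rm|^2\vol_{g_N}\big)\rightharpoonup 8\pi^2(\delta_{\Sigma_-}+\delta_{\Sigma_+}).
\]
\item[(d)] The metric $g_N$ is invariant under the group $\cG$ of Section \ref{sec:approx}, and its Einstein operator \eqref{eq:P} is injective on $\cG$-invariant tensors.
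\end{enumerate}
\end{theorem}

The existence of some positive Einstein metric on these manifolds is not new. It was recently proved by Ozuch \cite{Ozu}, Li and Sun \cite{LS}, and Broder and Lafuente \cite{BL}, whose metrics are invariant under a $2$-torus, and by Chu and Stern \cite{CS}. By (a), our metrics have no such torus of isometries. They belong to the class of Einstein metrics with only a circle symmetry, which Anderson \cite[Section 3]{And} singled out as little explored. What we need from them is their finite symmetry and the nondegeneracy in (d).

Several ingredients come from earlier work. The idea of using $4$-manifolds with Heisenberg symmetry is that of \cite{BNS}. Near the link we use the periodic metric of Ooguri and Vafa \cite{OV}, which Gross and Wilson \cite{GW} introduced into gluing theory. Hyperk\"ahler gluing with collapsed circles and Heisenberg necks appears in \cite{Fos,HSVZ}. The passage to dimension $7$ is a perturbative form of the circle bundle construction of Wang and Ziller \cite{WZ}, and the passage to dimension $5$ follows \cite{GPT}.

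\begin{remark}
We do not settle the Einstein question in dimensions $4$, $5$, $6$ and $8$, nor the question for Ricci curvature in dimension $4$. Our examples say nothing about sectional curvature.
\end{remark}

The paper is organized as follows. Section \ref{sec:prelim} contains a perturbation statement and some formulae for Gibbons--Hawking metrics. Section \ref{sec:limit} constructs the limit metric, and Section \ref{sec:approx} inserts the monopoles into it. The linear theory has two halves. Section \ref{sec:jacobi} shows that the limit is nondegenerate, and Section \ref{sec:poincare} proves a coercive estimate near the monopoles. They are joined by a flux identity in Section \ref{sec:linear}. Theorem \ref{thm:four} is proved in Section \ref{sec:four}, and Theorem \ref{thm:main} in Section \ref{sec:groups}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Perturbing to an Einstein metric}
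We use the notation of \cite{Bes}. The \emph{Einstein operator} on symmetric $2$-tensors and the Bianchi operator are
\begin{equation}\label{eq:P}
P_g=\nabla^*\nabla-2\mathring R,\qquad B_gh=\delta h+\tfrac12\, d\tr h .
\end{equation}
The Lichnerowicz Laplacian is $\Delta_Lh=P_gh+\Ric\circ h+h\circ\Ric$, and by \cite[Theorem 1.174]{Bes}
\begin{equation}\label{eq:DRic}
D\Ric_g(h)=\tfrac12\Delta_Lh-\delta^*B_gh.
\end{equation}
If $\Ric=\lambda g$, then $P_g=\Delta_L-2\lambda$, and $\Delta_L$ commutes with $\tr$ and $\delta$.

A \emph{scale} on a closed manifold $(X,g_0)$ is a function $0<\ell\leqslant1$ which is $C$-Lipschitz and satisfies $|\nabla^j\Rm|\leqslant C_j\ell^{-2-j}$ for all $j$. For a tensor $h$, let $\norm h_j$ be the supremum over $x$ of the $C^{j,1/2}$ norm of $\exp_x^*h$ on the ball of radius $c\,\ell(x)$ in $T_xX$, with derivatives measured in units of $\ell(x)$. The Schauder estimate on these balls gives
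\begin{equation}\label{eq:schauder}
\norm h_2\leqslant C\big(\sup|h|+\norm{\ell^2P_{g_0}h}_0\big),
\end{equation}
with no assumption on the injectivity radius. In the next statement the constants depend only on $\lambda$, the dimension and the constants of the scale.

\begin{proposition}\label{prop:perturb}
Let $\cG$ be a compact group of isometries of $g_0$ preserving $\ell$, and let $\Lambda\geqslant1$. Suppose that $\norm h_2\leqslant\Lambda\norm{\ell^2P_{g_0}h}_0$ for all invariant $h$, and set $\eps:=\norm{\ell^2(\Ric(g_0)-\lambda g_0)}_0$. If $\Lambda^2\eps\leqslant c$, there is an invariant metric $g$ with $\Ric(g)=\lambda g$ and $\norm{g-g_0}_2\leqslant C\Lambda\eps$. Moreover, $P_g$ is injective on invariant tensors.
\end{proposition}

\begin{proof}
Write $g=g_0+h$ and $\cE_0=\Ric(g_0)-\lambda g_0$. By \eqref{eq:DRic},
\[
\Ric(g)-\lambda g+\delta_g^*B_{g_0}h=\cE_0+\tfrac12P_{g_0}h+\tfrac12(\cE_0\circ h+h\circ\cE_0)+\mathcal Q(h),
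\]
where $\mathcal Q(0)=0$ and $\norm{\ell^2(\mathcal Q(h)-\mathcal Q(h'))}_0\leqslant C(\norm h_2+\norm{h'}_2)\norm{h-h'}_2$ for small $h,h'$. The operator $P_{g_0}$ is elliptic, self-adjoint and equivariant, so it is invertible on invariant tensors. The contraction principle gives an invariant zero $h$ with $\norm h_2\leqslant C\Lambda\eps$, which is smooth by elliptic regularity. Since $\norm{\ell^2(P_g-P_{g_0})f}_0\leqslant C\Lambda\eps\norm f_2$, the operator $P_g$ satisfies the assumed estimate with constant $2\Lambda$.

Let $U$ be the vector field $g$-dual to $B_{g_0}h$, and let $\cE=\Ric(g)-\lambda g$. Then $\mathcal L_Ug=-2\cE$, and $B_g\cE=0$ by the Bianchi identity. Inserting this into $D\Ric_g(\mathcal L_Ug)=\mathcal L_U\Ric(g)$ gives
\[
P_g\cE=-\mathcal L_U\cE-2\,\cE\circ\cE .
\]
Hence $\norm\cE_2\leqslant C\Lambda\norm h_2\norm\cE_2\leqslant C\Lambda^2\eps\norm\cE_2$, and so $\cE=0$.
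\end{proof}

\subsection{Gibbons--Hawking metrics}
Let $V>0$ be harmonic on a domain in $\R^3$, or in $\R^2\times S^1$, apart from poles $p$ at which $V-T/(4\pi|x-p|)$ is smooth. Let $\theta$ be a connection on an $\R/T\Z$-bundle over the complement of the poles, with $d\theta=*dV$. Then
\[
g=V|dx|^2+V^{-1}\theta^2
\]
becomes a smooth hyperk\"ahler metric after one point is added over each pole \cite{GH}. Put $\omega_i^\pm=dx_i\wedge\theta\pm V{*dx_i}$. The forms $\omega_i^+$ are parallel, and we orient so that they are self-dual.

We identify a circle invariant anti-self-dual form $\varphi=\sum_j\varphi_j\omega_j^-$ with the vector field $(\varphi_j)$ on the base. Since $d\omega_j^-=-2\partial_jV\,dx_{123}$,
\begin{equation}\label{eq:dphi}
d\varphi=(*\curl\varphi)\wedge\theta-Vs(\varphi)\,dx_{123},\qquad s(\varphi):=V^{-2}\dv(V^2\varphi).
\end{equation}
Every invariant symmetric tensor can be written uniquely as
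\[
f=ug+\sum_i\omega_i^+\cdot\varphi_i .
\]
Here the dot is composition of skew endomorphisms, with the sign for which $\omega_i^+\cdot\omega_i^-$ is $+1$ on the plane of $dx_i,\theta$ and $-1$ on its orthogonal complement. As $\Delta_L$ commutes with parallel bundle maps,
\[
P_gf=(\Delta u)g+\sum_i\omega_i^+\cdot(dd^*+d^*d)\varphi_i .
\]
For compactly supported $f$, it follows from \eqref{eq:dphi} that
\begin{equation}\label{eq:form}
\int\langle P_gf,f\rangle\vol_g\geqslant cT\int\Big(|\nabla u|^2+\sum_i|\curl\varphi_i|^2+\sum_is(\varphi_i)^2\Big)dx .
\end{equation}

\begin{lemma}\label{lem:closed}
If $V\psi$ is harmonic away from the poles and $\nabla\psi$ is bounded near them, then $\omega_i^+\cdot\nabla\psi$ is smooth and lies in the kernel of $P_g$.
\end{lemma}

\begin{proof}
We have $\dv(V^2\nabla\psi)=V\dv\nabla(V\psi)=0$, so the anti-self-dual form $\nabla\psi$ is closed and coclosed. It is bounded, so its point singularities are removable.
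\end{proof}

\noindent\underline{\textbf{Conventions}}. Henceforth $k$ is a large integer, and
\[
N=2k,\qquad L=\log N,\qquad T=4\pi^2/N .
\]
Until Section \ref{sec:groups}, the constants $c,C$ do not depend on $N$. We write $x\lesssim y$ if for every $\eta>0$ there is $C_\eta$ with $x\leqslant C_\eta N^\eta y$. Thus $\lesssim$ absorbs powers of $L$. The Laplacian $\Delta$ is nonnegative.

\section{The limit metric}\label{sec:limit}

Let $\alpha,\beta\in\R/2\pi\Z$ and $t\in\R$, and let $\theta$ be a circle connection with $d\theta=d\beta\wedge d\alpha$. Consider
\begin{equation}\label{eq:ginfty}
g_\infty=\nu^2dt^2+a_1^2d\alpha^2+a_2^2d\beta^2+a_3^2\theta^2,\qquad a_i=e^{A_i(t)},\quad \nu=a_1a_2a_3 .
\end{equation}
The level sets of $t$ are Heisenberg manifolds, with Ricci eigenvalues $\frac12a_3^4\nu^{-2}(-1,-1,1)$. Therefore $\Ric=\lambda g_\infty$ is equivalent to
\begin{equation}\label{eq:ode2}
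\begin{gathered}
A_1''=A_2''=-\lambda\nu^2-\tfrac12a_3^4,\qquad A_3''=-\lambda\nu^2+\tfrac12a_3^4,\\
A_1'A_2'+A_2'A_3'+A_3'A_1'=-\lambda\nu^2-\tfrac14a_3^4 .
\end{gathered}
\end{equation}
We look for solutions with $A_1-A_2=t$. In terms of
\[
y=-(A_1+A_2+2A_3)',\qquad w=-2A_3',\qquad Z=a_3^4,\qquad Q=4\lambda\nu^2,\qquad E=Z-w^2,
\]
the equations become
\begin{equation}\label{eq:ode}
y'=Q,\quad w'=\tfrac12Q-Z,\quad Z'=-2wZ,\quad Q'=(w-2y)Q,\qquad y^2+E+Q=1 .
\end{equation}
The last equation is preserved by the first four. Setting $H=y-\frac12w$, we also have
\begin{equation}\label{eq:EH}
E'=-wQ,\qquad Q'=-2HQ,\qquad H'=\tfrac34Q+\tfrac12Z .
\end{equation}

\begin{proposition}\label{prop:limit}
There are $\lambda>0$, $v_0\in\R$ and a solution of \eqref{eq:ode2} on $\R$ such that $A_1-A_2=t$, $A_1(-t)=A_2(t)$ and $A_3$ is even. With $\bar V=v_0-t$, it satisfies
\begin{equation}\label{eq:asym}
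(a_1,a_2,a_3)=\big(e^t\bar V^{1/2},\ \bar V^{1/2},\ \bar V^{-1/2}\big)\big(1+O(t^2e^{2t})\big)\qquad\text{as }t\to-\infty,
\end{equation}
with the same bound on the derivatives of the error.
\end{proposition}

\begin{proof}
For $\kappa\in[0,1)$, solve \eqref{eq:ode} for $t\geqslant0$ with $(y,w,Z,Q)(0)=(0,0,\kappa,1-\kappa)$. Let $\mathcal A$ be the set of $\kappa\in(0,1)$ for which $w<0$ at some time. Let $\mathcal B$ be the set of $\kappa\in(0,1)$ for which $w>0>E$ at some time. Both sets are open. The set $\mathcal A$ contains $(\frac13,1)$. The set $\mathcal B$ contains all small $\kappa$, because for $\kappa=0$ we have $w=y/2$ and $E=-w^2$.

These sets are disjoint. Indeed, if $w>0>E$ at some time, then $E$ decreases while $w>0$. Since $w^2\geqslant-E$, the function $w$ stays positive from then on. If instead $w$ becomes negative, then $Q\leqslant2Z$ at the moment it leaves zero. While $w\leqslant0$ we have $(\log Q/Z)'=3w-2y<0$, so $w'<0$ from then on.

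As $(0,1)$ is connected, some $\kappa$ lies in neither set. For this $\kappa$ we have $w\geqslant0$ and $E\geqslant0$. Then $y,Q\leqslant1$ and $w^2\leqslant Z\leqslant\kappa$, so the solution exists for all $t\geqslant0$. By \eqref{eq:EH}, $Q$ decays exponentially and $E$ is nonincreasing. Since $w'=\frac12Q-E-w^2$ and $w\geqslant0$, the limit of $E$ is zero. Hence $E=\int_t^\infty wQ$ and $1-y$ decay exponentially.

The function $v=Z^{-1/2}$ satisfies $v'=wv\geqslant0$ and $1-(v')^2=Ev^2$. Thus $v=O(t)$, and $v'\to1$ exponentially. Now $Q'/Q=v'/v-2y$ gives $Q=O(te^{-2t})$, and then
\[
1-y=O(te^{-2t}),\qquad E=O(e^{-2t}),\qquad v=t+v_0+O(t^2e^{-2t})
\]
for some $v_0$. Extend $y,w$ as odd functions and $Z,Q$ as even functions, and put
\[
A_3=\tfrac14\log Z,\qquad A_1=-A_3-\tfrac12\int_t^\infty(1-y),\qquad A_2=A_1-t .
\]
Then $\lambda:=Q/4\nu^2$ is constant, \eqref{eq:ode2} holds, and $A_1+A_2$ is even. The expansions at $+\infty$ give \eqref{eq:asym} by symmetry. The derivative bounds follow from the equations.
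\end{proof}

We fix this solution and this $\lambda$. With $\rho=e^t$, \eqref{eq:asym} says that $g_\infty$ is asymptotic to the Gibbons--Hawking metric
\[
\bar g=\bar V(d\rho^2+\rho^2d\alpha^2+d\beta^2)+\bar V^{-1}\theta^2,\qquad\bar V=v_0-\log\rho,
\]
of a uniformly charged circle. The next two lemmas will give its nondegeneracy.

\begin{lemma}\label{lem:shoot}
Let $(\dot y,\dot w,\dot Z,\dot Q)$ solve the linearization of \eqref{eq:ode}, with $\dot y(0)=\dot w(0)=0$. If $\dot Z/Z=O(1)$ and $\dot Q/Q=O(t)$ as $t\to+\infty$, then this solution is zero.
\end{lemma}

\begin{proof}
We have $\dot Q(0)=-\dot Z(0)$, so if the solution is nonzero we may assume $\dot Z(0)=1$. The variations of $E$ and $-w$ at fixed $y$ are
\[
\hat E=\dot Z-2w\dot w+w\dot y,\qquad \hat n=-\dot w+w'\dot y/Q .
\]
Differentiating, and using the linearized constraint $\dot Q=-2y\dot y-\dot Z+2w\dot w$, gives
\[
\hat E'=Q\hat n,\qquad\hat n'=(1+Z/Q)\hat E-2w\hat n .
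\]
As $\hat E(0)=1$ and $\hat n(0)=0$, both functions are positive for $t>0$, and $\hat E\geqslant1$. On the other hand, $\dot Z=O(t^{-2})$ and $\dot Q$ are integrable, so $\dot y$ and $\dot w$ are bounded. Since $w\to0$, we get $\hat E\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:scalar}
If $u(t)$ is even, $\Delta_{g_\infty}u=2\lambda u$, and $u'\to0$ as $t\to+\infty$, then $u=0$.
\end{lemma}

\begin{proof}
The equation is $u''=-\frac12Qu$. If $u\neq0$, we may assume $u(0)=1$. By \eqref{eq:EH}, $f=u''+2Hu'$ satisfies $f'=(Q+Z)u'$. Now $f(0)<0$, and $u'<0$ for small $t>0$. At a first positive zero of $u'$ we would have both $f\leqslant f(0)$ and $f=u''\geqslant0$. So $u'<0$ and $f\leqslant f(0)$ for all $t>0$. But $u=O(t)$ and $H$ is bounded, so $f\to0$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Parametrize $S^3\subset\mathbb C^2$ by $(e^{t+i\alpha},e^{i\beta})/\sqrt{1+e^{2t}}$, so that $\Sigma_\pm=\{t=\pm\infty\}$, and set $\rho=e^{-|t|}$. Let $\Gamma$ be the finite group generated by
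\[
\tau_1\colon\alpha\mapsto\alpha+\tfrac{2\pi}k,\qquad\tau_2\colon\beta\mapsto\beta+\tfrac{2\pi}k,\qquad\alpha\mapsto-\alpha,\qquad\beta\mapsto-\beta,
\]
and the \emph{swap} $(t,\alpha,\beta)\mapsto(-t,\beta,\alpha)$. Define $\sgn\gamma=\pm1$ by $\gamma^*(d\beta\wedge d\alpha)=(\sgn\gamma)\,d\beta\wedge d\alpha$. The \emph{nuts} are the points $\beta=2\pi j/N$ of $\Sigma_-$ and their images under the swap. We describe everything on $\{t\leqslant0\}$, in the coordinates $x=(\rho\cos\alpha,\rho\sin\alpha,\beta)$, and extend it by the swap.

With $K_0,K_1$ the modified Bessel functions, put
\begin{equation}\label{eq:V}
V=v_0-\log\rho+2\sum_{j\geqslant1}K_0(jN\rho)\cos jN\beta,\qquad \xi=2\rho\sum_{j\geqslant1}K_1(jN\rho)\sin jN\beta .
\end{equation}
The function $V$ is the Ooguri--Vafa potential \cite{OV}, \cite[Section 3]{GW}. It is harmonic except for a pole $\pi/(N|x-p|)$ at each nut $p$, and $V-v_0-L$ is a fixed function of $Nx$. The identities $K_0'=-K_1$ and $(rK_1)'=-rK_0$ show that, for $\rho>0$,
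\begin{equation}\label{eq:xi}
*dV=d\beta\wedge d\alpha+d(\xi\,d\alpha),\qquad\text{and}\qquad \beta V-\xi\ \text{ is harmonic}.
\end{equation}
In particular $\partial_\beta\xi=-1-\rho\,\partial_\rho V$. Integrating in $\beta$ shows that $\xi$ is smooth on $\Sigma_-$ away from the nuts, and that $\xi-\pi(\beta-\beta_p)/(N|x-p|)$ is smooth near a nut $p$. Let $\mathsf d$ be $N$ times the Euclidean distance to the nuts. For $\rho\leqslant N^{-1/2}$ we obtain
\begin{equation}\label{eq:Vbounds}
\begin{gathered}
c(L+\mathsf d^{-1})\leqslant V\leqslant C(L+\mathsf d^{-1}),\qquad|\nabla V|\leqslant CN(\mathsf d^{-1}+\mathsf d^{-2}),\\
|\xi|\leqslant CN^{-1},\qquad|\nabla\xi|\leqslant C(1+\mathsf d^{-1}).
\end{gathered}
\end{equation}
We shall use two radii,
\[
\rho_1=L^2/N,\qquad\rho_2=R/N,\quad\text{where }R=N^{1/10}.
\]
For $\rho\geqslant\rho_1$, the functions $V-\bar V$ and $\xi$ and their derivatives are smaller than any power of $N^{-1}$. Let $\chi_i$ be a standard cut-off function of $\rho/\rho_i$, equal to $1$ for $\rho\leqslant\rho_i$ and to $0$ for $\rho\geqslant2\rho_i$.

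Let $S^\circ$ be the complement of the nuts in $S^3$. The closed form
\[
F=d\beta\wedge d\alpha+d(\chi_1\xi\,d\alpha)
\]
equals $*dV$ near $\Sigma_-$. It extends to $S^\circ$ so that $\gamma^*F=(\sgn\gamma)F$ for $\gamma\in\Gamma$. Its flux is $-T$ around each nut of $\Sigma_-$ and $+T$ around each nut of $\Sigma_+$. Hence it is the curvature of a connection $\theta$ on an $\R/T\Z$-bundle $M^\circ\to S^\circ$. As $S^\circ$ is simply connected, each $\gamma\in\Gamma$ has a lift with $\gamma^*\theta=(\sgn\gamma)\theta$, unique up to the circle action. These lifts form a compact group $\cG$.

On $\{\rho\leqslant N^{-1/2}\}$ let $g_\OV$ be the Gibbons--Hawking metric of $V$ and of the connection $\theta+(1-\chi_1)\xi\,d\alpha$. Define $g_\infty$ by \eqref{eq:ginfty}, using $\theta$, and set
\[
\hat g=\chi_1g_\OV+(1-\chi_1)g_\infty .
\]
Adding a point over each nut gives a closed Riemannian manifold $(M_N,\hat g)$, on which $\cG$ acts by isometries.

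\begin{lemma}\label{lem:error}
The function $\ell=(\rho+N^{-1})/L$ is a scale for $\hat g$, with constants independent of $N$. For $\rho_1\leqslant r\leqslant\frac12N^{-1/2}$ we have $\norm{\hat g-g_\OV}_j\lesssim r^2$ on $\{\rho\leqslant r\}$. Moreover,
\[
\norm{\ell^2(\Ric(\hat g)-\lambda\hat g)}_0\lesssim N^{-2}.
\]
\end{lemma}

\begin{proof}
Where $\rho\geqslant N^{-1}$, the formulae \eqref{eq:asym} and \eqref{eq:V} give $|\nabla^j\Rm|\leqslant C_j\rho^{-2-j}$. Where $\rho\leqslant N^{-1}$, use the coordinates $x'=NL(x-p)$ about the nearest nut $p$. Then $N^2L\,g_\OV$ is the Gibbons--Hawking metric with potential
\begin{equation}\label{eq:TN}
V/L=1+\pi/|x'|+O(L^{-1}),
\end{equation}
where the error term is smooth with all derivatives $O(L^{-1})$. So its curvature and the derivatives of its curvature are bounded. This proves the first claim. The second follows from \eqref{eq:asym}, since $\bar g$ and $g_\OV$ differ negligibly for $\rho\geqslant\rho_1$. Finally, $\hat g$ is Einstein for $\rho\geqslant2\rho_1$. On the remaining region $g_\OV$ is Ricci-flat and $\ell^2\lesssim N^{-2}$.
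\end{proof}

\section{Jacobi fields}\label{sec:jacobi}

Let $e^0,\dots,e^3$ be the orthonormal coframe $\nu\,dt$, $a_1d\alpha$, $a_2d\beta$, $a_3\theta$ of $g_\infty$. We identify a function $h(t)\in\R^4$ with the tensor $\sum h_\mu(e^\mu)^2$. Then $\nu^2P_{g_\infty}$ acts as
\[
\cP=-\frac{d^2}{dt^2}+\mathcal M(t),\qquad(\mathcal Mh)_\mu=2\sum_{\mu'\neq\mu}\big(\gamma_{\mu\mu'}(h_\mu-h_{\mu'})-k_{\mu\mu'}h_{\mu'}\big).
\]
Here $\gamma_{0i}=(A_i')^2$ and $\gamma_{ij}=Z/4$ come from the connection forms, and the $k_{\mu\mu'}$ are the sectional curvatures multiplied by $\nu^2$:
\[
k_{03}=k_{12}=-A_1'A_2'-\tfrac34Z,\quad k_{02}=k_{13}=-A_1'A_3'+\tfrac14Z,\quad k_{01}=k_{23}=-A_2'A_3'+\tfrac14Z .
\]
The matrix $\mathcal M$ is symmetric. As $t\to-\infty$, it converges to a matrix with eigenvalues $0,0,0,4$. It differs by $O(t^2e^{2t})$ from the corresponding matrix for $\bar g$.

Consider the following tensors for the metric $g_\OV$:
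\[
J_1^N=g_\OV,\qquad J_2^N=\omega_3^+\cdot\nabla(\beta-\xi/V),\qquad J_3^N=\sum_{i=1}^2\omega_i^+\cdot\nabla(x_i/V).
\]
They are uniformly bounded by \eqref{eq:Vbounds}. By \eqref{eq:xi} and Lemma \ref{lem:closed}, they are smooth and annihilated by $P_{g_\OV}$. Replacing $(V,\xi)$ by $(\bar V,0)$, which is a negligible change for $\rho\geqslant\rho_1$, gives three solutions for $\bar g$:
\begin{gather*}
\bar J_1=(1,1,1,1),\qquad\bar J_2=(-1,-1,1,1),\\
\bar J_3=\big(\bar V^{-2},\,-\bar V^{-2},\,-2\bar V^{-1}-\bar V^{-2},\,2\bar V^{-1}+\bar V^{-2}\big).
\end{gather*}

Exponential dichotomies persist under perturbations that tend to zero \cite[Lecture 4]{Cop}. We apply this to $\cP$ on $(-\infty,0]$, with weights $e^{\mu t}$, $\mu\neq0,\pm2$. It gives the following facts, in which $\eta>0$ is arbitrarily small and the bounds apply to both $h$ and $h'$.
\begin{enumerate}
\item[(i)] All solutions of $\cP h=0$ are $O(e^{-(2+\eta)t})$. Those which are $O(e^{-\eta t})$ form a $7$-dimensional space. Those which are $O(e^{(2-\eta)t})$ form a line, spanned by some $J_4$.
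\item[(ii)] If $f=O(e^{(2-\eta)t})$, then $\cP h=f$ has a solution with the same bound.
\end{enumerate}
By (ii), there are solutions $J_i=\bar J_i+O(e^{(2-\eta)t})$ of $\cP J_i=0$ for $i=1,2,3$. Let $\mathscr R$ be the span of $J_1,\dots,J_4$. Every $h\in\mathscr R$ satisfies
\begin{equation}\label{eq:regular}
h=O(1),\qquad h'\to0,\qquad h_0-h_1\to0\qquad\text{as }t\to-\infty .
\end{equation}

The Wronskian $W(f,h)=f\cdot h'-f'\cdot h$ is a symplectic form on the $8$-dimensional space of solutions. By \eqref{eq:regular}, $\mathscr R$ is Lagrangian. So is the space $\mathscr S$ of swap invariant solutions, which is defined by
\begin{equation}\label{eq:sym}
h_0'=h_3'=0,\qquad h_1=h_2,\qquad h_1'+h_2'=0\qquad\text{at }t=0 .
\end{equation}

\begin{proposition}\label{prop:nondeg}
$\mathscr R\cap\mathscr S=0$.
\end{proposition}

\begin{proof}
Let $h\in\mathscr R\cap\mathscr S$. Its trace satisfies the hypotheses of Lemma \ref{lem:scalar}, so $\tr h=0$. Next, $\delta h=du$ for an even function $u$ with
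\[
u'=-h_0'-\sum_iA_i'(h_0-h_i).
\]
This tends to zero at infinity by \eqref{eq:regular} and \eqref{eq:asym}. Since $\Delta_L$ commutes with $\delta$, we have $\Delta u=2\lambda u$ after adding a constant to $u$. Lemma \ref{lem:scalar} gives $\delta h=0$. By \eqref{eq:DRic}, $h$ solves the linearized Einstein equation.

We now bring $g_\infty+2sh$ to the form \eqref{eq:ginfty}, to first order in $s$. As $\tr h=0$, the new time coordinate is $t+s\sigma$, where $\sigma'=2h_0$ and $\sigma(0)=0$. So the functions
\[
\dot A_i=h_i-\sigma A_i'
\]
solve the linearization of \eqref{eq:ode2} and have the symmetry of the $A_i$. In particular $\dot A_1-\dot A_2=4bt$ for some constant $b$. The rescaling $A_i(t)\mapsto A_i(e^{4s}t)+s\,(1,1,2)_i$ preserves \eqref{eq:ode2}, and so gives another solution,
\[
S=(1+4tA_1',\ 1+4tA_2',\ 2+4tA_3'),\qquad S_1-S_2=4t .
\]
As $t\to+\infty$ we have $\sigma=O(t)$, $A_2'\to-1$, $A_1',A_3'=O(t^{-1})$ and $A_2''=O(t^{-2})$, while $A_1'+A_3'$ decays exponentially. Thus $\dot A-bS$ is $O(t)$, its third component is bounded, and it preserves the condition $A_1-A_2=t$. By Lemma \ref{lem:shoot} it changes neither $Z$ nor $Q$. Hence $\dot A=bS$.

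To find $b$, consider the variation of the logarithm of the cone angle at $\Sigma_+$,
\[
\Theta(\dot A)=\lim_{t\to+\infty}\big(\dot A_2'/A_2'-\dot A_1-\dot A_3\big).
\]
The asymptotics above give $\Theta(S)=4-3=1$. They also give
\[
\Theta(\dot A)=\lim(-2h_0-h_1-h_3)=\lim(h_2-h_0)=0,
\]
by \eqref{eq:regular} and the swap. So $b=0$ and $h_i=\sigma A_i'$. Now $\tr h=0$ reads $\frac12\sigma'+\sigma\,(\log\nu)'=0$. Since $\sigma(0)=0$, we conclude that $\sigma=0$ and $h=0$.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $t_1=\log2\rho_1$, and let $h\colon[t_1,0]\to\R^4$ satisfy \eqref{eq:sym}. Suppose that
\[
|h(t_1)|+|h'(t_1)|\lesssim1,\qquad\sup|\cP h|\lesssim\eps,\qquad|W(J_i,h)(t_1)|\lesssim\eps\quad(i=1,2,3).
\]
Then $|h|\lesssim\eps+(N\rho)^{-2}$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:nondeg} there is a basis $J_j^*$ of $\mathscr S$ with $W(J_i,J_j^*)=\delta_{ij}$. The $7$-dimensional space in (i) is $W$-orthogonal to $J_4$, so it is the whole $W$-orthogonal of $J_4$. It therefore contains $J_1^*,J_2^*,J_3^*$. Since $|t_1|\leqslant L$, on $[t_1,0]$ we get
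\[
|J_i|+|J_i^*|\lesssim1\quad(i\leqslant3),\qquad|J_4|+|J_4'|\lesssim\rho^2,\qquad|J_4^*|\lesssim\rho^{-2}.
\]
At each time,
\[
h=\sum_{i=1}^4\big(W(J_i,h)J_i^*-W(J_i^*,h)J_i\big).
\]
For any solution $J$ we have $W(J,h)'=-J\cdot\cP h$. We integrate this from $t_1$ when $J=J_i$, and from $0$ when $J=J_i^*$, using $W(J_i^*,h)(0)=0$. For $i\leqslant3$ both Wronskians are $\lesssim\eps$. For $i=4$ we get $|W(J_4,h)|\lesssim\rho_1^2+\eps\rho^2$ and $|W(J_4^*,h)|\lesssim\eps\rho^{-2}$. The claim follows.
\end{proof}

\section{A Poincar\'e inequality near the monopoles}\label{sec:poincare}

The form \eqref{eq:form} is nonnegative, but it nearly vanishes on tensors that move the nuts relative to each other. The symmetry rules these out.

\begin{proposition}\label{prop:poincare}
Let $f$ be a symmetric tensor supported in $\{t<0,\ \rho\leqslant2\rho_2\}$ and invariant under the stabilizer of $\Sigma_-$ in $\cG$. Then, with respect to $g_\OV$,
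\[
\int|f|^2\vol\lesssim\rho_2^2\int\langle P_{g_\OV}f,f\rangle\vol .
\]
\end{proposition}

\begin{proof}
Rescale the base by $N$ and divide by $\tau_2$. Then $f=ug_\OV+\sum\omega_i^+\cdot\varphi_i$ is supported over the cylinder $D\subset\R^2\times\R/4\pi\Z$ of radius $2R$. This cylinder contains two nuts, and $\mathsf d$ is the distance to them. In this proof $\norm\cdot$ is the Euclidean $L^2(D)$ norm. On $D$ we have $V\geqslant1$ and $c\,\mathsf d^{-1}\leqslant V\lesssim1+\mathsf d^{-1}$. By \eqref{eq:form}, it suffices to prove that
\begin{equation}\label{eq:goal}
\norm{Vu}\lesssim R\norm{\nabla u},\qquad\norm{V\varphi_i}\lesssim R\big(\norm{\curl\varphi_i}+\norm{s(\varphi_i)}\big).
\end{equation}
The first inequality follows from those of Hardy and Poincar\'e.

For the second, take the $L^2$ Hodge decomposition $\varphi_i=\nabla\psi_i+\zeta_i$ on $\R^2\times\R/4\pi\Z$, with $\dv\zeta_i=0$ and $\int_D\psi_i=0$. By the Fourier transform, the $L^2$ norms of $\nabla\zeta_i$ and $\zeta_i$ are the $L^2$ and $\dot H^{-1}$ norms of $\curl\varphi_i$. This curl has mean zero and is supported in $D$. So the Poincar\'e inequality on $D$ gives $\norm{\zeta_i}\leqslant CR\norm{\curl\varphi_i}$. Together with Hardy's inequality,
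\begin{equation}\label{eq:zeta}
\norm{V\zeta_i}\lesssim R\norm{\curl\varphi_i}.
\end{equation}

Since $\varphi_i$ is bounded, $\psi_i\in W^{1,q}_{\mathrm{loc}}$ for all $q<\infty$, and so $\psi_i$ is continuous. We claim that it vanishes at both nuts. An element of $\cG$ covering a Euclidean motion with linear part $O$ multiplies $\theta$ by $\det O$. It therefore acts on both triples $\omega_i^\pm$ by $(\det O)O$. Hence the matrix with rows $\varphi_i$ is an invariant Euclidean $2$-tensor, and $(\psi_1,\psi_2,\psi_3)$ is an invariant vector field. Each nut is fixed by the rotation $\tau_1$ and by the reflection $x_3\mapsto-x_3$. No nonzero vector is invariant under both, which proves the claim.

On the unit ball about a nut, the one-dimensional Hardy inequality along rays now gives $\int\mathsf d^{-4}\psi_i^2\leqslant4\int\mathsf d^{-2}|\nabla\psi_i|^2$. Also $\norm{\psi_i}\leqslant CR\norm{\nabla\psi_i}$. Therefore
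\begin{equation}\label{eq:psi}
\norm{V^2\psi_i}\lesssim R\norm{V\nabla\psi_i}\leqslant R\big(\norm{V\varphi_i}+\norm{V\zeta_i}\big).
\end{equation}
Finally, integration by parts gives
\[
\norm{V\varphi_i}^2=-\int V^2s(\varphi_i)\psi_i+\int V^2\varphi_i\cdot\zeta_i .
\]
The boundary terms on small spheres about the nuts are bounded by a multiple of $\sup|\psi_i|$ on those spheres, so they tend to zero. Inserting \eqref{eq:zeta} and \eqref{eq:psi} proves \eqref{eq:goal}.
\end{proof}

\section{The linear estimate}\label{sec:linear}

\begin{theorem}\label{thm:linear}
For large $N$, every $\cG$-invariant symmetric tensor $h$ on $M_N$ satisfies
\[
\norm h_2\leqslant CN^{1/4}\norm{\ell^2P_{\hat g}h}_0 .
\]
\end{theorem}

\begin{proof}
By \eqref{eq:schauder}, it suffices to exclude, for large $N$, an invariant $h$ with
\[
\sup|h|=1,\qquad\norm{\ell^2P_{\hat g}h}_0\leqslant\eps:=N^{-1/4}.
\]
Such an $h$ has $\norm h_2\leqslant C$. By the swap symmetry we may work on $\{t\leqslant0\}$.

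\smallskip\noindent\emph{Step 1: averaging.}
On $\{\rho\geqslant2\rho_1\}$ we have $\hat g=g_\infty$. The components of $h$ in the coframe $e^\mu$ are functions of $(t,\alpha,\beta)$, of period $2\pi/k$ in $\alpha$ and $\beta$. Their second derivatives in $\alpha,\beta$ are $\lesssim\rho^{-2}$. So their average $\bar h(t)$ over $(\alpha,\beta)$ satisfies
\begin{equation}\label{eq:osc}
|h-\bar h|\lesssim(N\rho)^{-2}.
\end{equation}
The two reflections act on $e^0,\dots,e^3$ by four distinct characters, so $\bar h$ is diagonal. The swap gives \eqref{eq:sym}. The coefficients of $P_{g_\infty}$ in this coframe depend only on $t$, so $P_{g_\infty}$ commutes with averaging. Since $\nu\lesssim\ell$, we get $|\cP\bar h|\lesssim\eps$ and $|\bar h|+|\bar h'|\lesssim1$.

\smallskip\noindent\emph{Step 2: the flux out of the cluster.}
Let $\Omega=\{\rho\leqslant2\rho_1\}$ and $i\in\{1,2,3\}$. On $\Omega$ we have $\norm{J_i^N}_2\leqslant C$ by the Schauder estimate, and $|P_{\hat g}J_i^N|\lesssim N^{-2}\ell^{-2}$ by Lemma \ref{lem:error}. On $\partial\Omega$, the components of $J_i^N$ and their $t$-derivatives agree with those of $J_i$ up to $\lesssim N^{-2}$. Green's formula therefore gives
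\[
\bigg|\frac1{4\pi^2T}\int_\Omega\big(\langle P_{\hat g}h,J_i^N\rangle-\langle h,P_{\hat g}J_i^N\rangle\big)\vol+W(J_i,\bar h)(t_1)\bigg|\lesssim N^{-2}.
\]
By \eqref{eq:Vbounds}, $\int_\Omega\ell^{-2}\vol\lesssim T$. Hence $|W(J_i,\bar h)(t_1)|\lesssim\eps$. Lemma \ref{lem:ode} and \eqref{eq:osc} now give
\begin{equation}\label{eq:outer}
|h|\lesssim\eps+R^{-2}\lesssim R^{-2}\qquad\text{for }\rho\geqslant\tfrac12\rho_2 .
\end{equation}

\smallskip\noindent\emph{Step 3: the interior.}
Use the metric $g_\OV$ and the measure $d\mu=T^{-1}\vol$, whose projection to the base is $V\,dx$. On $\{\rho\leqslant2\rho_2\}$, Lemma \ref{lem:error} gives $|P_{g_\OV}h|\lesssim(\eps+\rho_2^2)\ell^{-2}\lesssim\eps\ell^{-2}$. On the same region $\int\ell^{-4}d\mu\lesssim N^2$ and $\int|d\chi_2|^2d\mu\lesssim1$. Let $I=\norm{\chi_2h}_{L^2(\mu)}$. By Proposition \ref{prop:poincare} and \eqref{eq:outer},
\[
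I^2\lesssim\rho_2^2\int\big(\chi_2^2\langle P_{g_\OV}h,h\rangle+|d\chi_2|^2|h|^2\big)d\mu\lesssim\rho_2^2\big(\eps NI+R^{-4}\big).
\]
Consequently
\begin{equation}\label{eq:upper}
I\lesssim N^{-1}(R^2\eps+R^{-1})\lesssim N^{-1-1/20}.
\end{equation}

By \eqref{eq:outer}, $|h|$ attains the value $1$ at a point with $\rho<\frac12\rho_2$. We have $|\nabla h|\leqslant CNL$. By \eqref{eq:Vbounds}, a Euclidean segment of length $r$ in the base has a horizontal lift of length at most $C(L^{1/2}r+(r/N)^{1/2})$. So $|h|\geqslant\frac12$ over a Euclidean ball of radius $cN^{-1}L^{-2}$, and over its $k$ disjoint translates by $\tau_2$. This gives $I^2\geqslant cN^{-2}L^{-6}$, which contradicts \eqref{eq:upper} for large $N$.
\end{proof}

\section{Einstein metrics in dimension four}\label{sec:four}

\begin{proof}[Proof of Theorem \ref{thm:four}]
By Lemma \ref{lem:error} and Theorem \ref{thm:linear}, Proposition \ref{prop:perturb} applies with $\Lambda=CN^{1/4}$ and $\eps\lesssim N^{-2}$. It gives a $\cG$-invariant metric $g_N$ with $\Ric(g_N)=\lambda g_N$ and
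\[
\norm{g_N-\hat g}_2\lesssim N^{-7/4},
\]
and it gives (d). Part (b) follows from the definition of $\hat g$. The convergence to Taub--NUT in (c) follows from \eqref{eq:TN}.

The circle action has $2N$ fixed points, so $\chi(M_N)=2N$ and the measures in (c) have total mass $16\pi^2$. Over compact subsets of $S^3\setminus(\Sigma_-\cup\Sigma_+)$ the curvature is bounded and the volume is $O(N^{-1})$. So any weak limit of these measures is supported on the link. It is invariant under the swap and under all translations in $\alpha$ and $\beta$. This proves (c).

The bundle $M^\circ$ has a simply connected base and Euler number $\pm1$ around each nut, so $M_N$ is simply connected. It is spin, because $M^\circ$ is parallelizable. A closed simply connected $4$-manifold with a smooth circle action and orbit space $S^3$ is a connected sum of copies of $S^4$, $\pm\mathbb{CP}^2$ and $S^2\times S^2$ \cite{Fin}. Hence $M_N\cong\#_{N-1}(S^2\times S^2)$.

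It remains to identify the identity component of the isometry group. A closed simply connected $4$-manifold with an effective action of a nonabelian compact connected Lie group has $\chi\leqslant4$ \cite{MP}. So this component is a torus containing our circle. It fixes the $2N$ nuts, and therefore has rank at most two. If the rank were two, the orbit space would be a disc with the nuts on its boundary \cite{OR}. Every isometry would then preserve or reverse their cyclic order. But a lift of $\tau_1$ fixes the $N$ nuts on $\Sigma_-$ and moves those on $\Sigma_+$, which is impossible for such a permutation. This proves (a).
\end{proof}

\section{Fundamental groups}\label{sec:groups}

Fix a large $N=2k$ and write $(M,g)=(M_N,g_N)$. Constants may now depend on $N$. The commutator of the lifts of $\tau_1$ and $\tau_2$ lies in the circle, and so it fixes the nuts. To remove these fixed points we add a second circle, under which only every other nut is charged.

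\subsection{A free action in dimension five}

\begin{proposition}\label{prop:free}
There is a simply connected principal circle bundle $Y\to M$, with a connection $\vartheta$, such that:
\begin{enumerate}
\item[(a)] every element of $\cG$ lifts to a bundle map that sends $\vartheta$ to $\pm\vartheta$;
\item[(b)] $G_k$ acts freely on $Y$ by bundle automorphisms that preserve $\vartheta$ and cover elements of $\cG$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the nut $p$ at angle $2\pi j/N$ on either circle, let $q_p\in\{0,1\}$ be the parity of $j$. This labelling is $\Gamma$-invariant. The fluxes of $q_pF$ around the nuts add up to zero, so there is a closed $2$-form $F'$ on $S^\circ$ equal to $q_pF$ near each nut $p$. By averaging we arrange that $\gamma^*F'=(\sgn\gamma)F'$.

Let $Y^\circ\to S^\circ$ be the principal bundle with group $\mathbb T=(\R/T\Z)^2$ and connection $(\theta,\theta')$ of curvature $(F,F')$. Its Chern classes around the nuts are $\pm(1,0)$ and $\pm(1,1)$. These generate $\Z^2$, so $Y^\circ$ is simply connected.

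Choose a $\Gamma$-invariant function $q$ on $S^3$ which equals $q_p$ near each $p$. Then $\vartheta=\frac{2\pi}T(\theta'-q\theta)$ is a connection on the circle bundle $Y^\circ\to M^\circ$, and it is flat near the nuts. A punctured $4$-ball is simply connected, so the bundle and the connection extend over $M$. This defines $Y$, which is simply connected as well. Each $\gamma\in\Gamma$ lifts to $Y^\circ$, uniquely up to $\mathbb T$, so as to multiply $(\theta,\theta')$ by $\sgn\gamma$. These lifts send $\vartheta$ to $\pm\vartheta$, and hence extend to $Y$. This proves (a).

Denote lifts of $\tau_1,\tau_2$ by the same letters. They commute with $\mathbb T$. Their commutator $\mathsf z$ is the element of $\mathbb T$ given by the holonomy around a fundamental square for $\langle\tau_1,\tau_2\rangle$ in the torus $\{t=0\}$. The flux of $(F,F')$ through this torus is $\pm(2kT,kT)$, and the torus consists of $k^2$ such squares. Therefore
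\[
\mathsf z=\pm(2T/k,\ T/k),
\]
which has order $k$. The torus $\mathbb T$ acts freely on $Y^\circ$. On the fibre of $Y$ over a nut $p$, the element $(s,s')$ acts as rotation by $s'-q_ps$. For $\mathsf z$ this is $\pm T/k$, for both values of $q_p$. So $\langle\mathsf z\rangle$ acts freely on $Y$.

The powers $\tau_1^k$ and $\tau_2^k$ lie in $\mathbb T$. After multiplying $\tau_1,\tau_2$ by suitable elements of $\mathbb T$, we may assume that $\tau_1^k=\tau_2^k=\mathsf z$. They then generate a group of order $k^3$, which is $G_k$. Suppose that an element $\tau_1^a\tau_2^b\mathsf z^c\neq1$ has a fixed point in $Y$. Then it has one in $S^3$, so $k$ divides $a$ or $b$. It therefore lies in $\langle\tau_1\rangle$ or in $\langle\tau_2\rangle$. These groups are cyclic of order $k^2$, and each of their nontrivial subgroups meets $\langle\mathsf z\rangle$ nontrivially. So a nontrivial power of $\mathsf z$ has a fixed point, a contradiction.
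\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Add to $\vartheta$ the unique coexact $1$-form on $M$ that makes its curvature $\Phi$ harmonic. The new connection is still $G_k$-invariant, and $\Phi\neq0$ because $Y$ is simply connected. For the metric $g+f^2\vartheta^2$, with unit vertical vector $e$ and horizontal $U$, we have
\begin{gather*}
\Ric(e,e)=\frac{\Delta f}f+\frac{f^2}2|\Phi|^2,\qquad\Ric(e,U)=\pm\frac1{2f^2}\,d^*(f^3\Phi)(U),\\
\Ric(U,U)=\lambda|U|^2-\frac{\nabla^2f(U,U)}f-\frac{f^2}2|\iota_U\Phi|^2 .
\end{gather*}
Let $b>0$ be the mean of $\frac12|\Phi|^2$, and let $u$ be the solution of $\Delta u=b-\frac12|\Phi|^2$ with mean zero. Take $f=\eps(1+\eps^2u)$. For $|U|=1$, the three expressions are $b\eps^2+O(\eps^4)$, $O(\eps^3)$ and $\lambda+O(\eps^2)$. So $\Ric>0$ for small $\eps$. The metric is $G_k$-invariant and descends to $Y/G_k$.
\end{proof}

\subsection{Einstein metrics in dimension seven}

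\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
View $S^3$ as the unit quaternions. Let $\sigma_1,\sigma_2,\sigma_3$ be left invariant orthonormal $1$-forms, with $\sigma_3$ dual to the right action of $\mathrm U(1)$. The metric $g_S=r^2\sum\sigma_i^2$, with $r^2=2/\lambda$, has $\Ric=\lambda g_S$. For an integer $m\geqslant1$, the circle $\mathrm U(1)/\Z_m$ acts freely on $S^3/\Z_m$. Let
\[
X_m=Y\times_{S^1}(S^3/\Z_m),\qquad g_m=g+r^2(\sigma_1^2+\sigma_2^2+\hat\sigma^2),\qquad\hat\sigma=\sigma_3+m^{-1}\vartheta,
\]
with $\vartheta$ as in Proposition \ref{prop:free}. The manifold $X_m$ fibres over $S^2$ with fibre $Y$, so it is simply connected. The group $G_k$ acts on each fibre as it does on $Y$, so it acts freely on $X_m$.

Let $\cG_m$ be the closed group of isometries of $g_m$ generated by $\mathrm{SU}(2)$ acting on the left, $\mathrm U(1)$ acting on the right, and the lifts in Proposition \ref{prop:free}. A lift that reverses $\vartheta$ is combined with right multiplication by a unit quaternion that inverts $\mathrm U(1)$. In particular $G_k\subset\cG_m$. Every $\cG_m$-invariant symmetric tensor has the form
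\begin{equation}\label{eq:KK}
h+u_1(\sigma_1^2+\sigma_2^2+\hat\sigma^2)+u_2(\sigma_1^2+\sigma_2^2-2\hat\sigma^2)+\varsigma\odot\hat\sigma,
\end{equation}
where $h$ is a $\cG$-invariant tensor on $M$, the $u_i$ are $\cG$-invariant functions, and $\varsigma$ is a $1$-form on $M$.

Over a ball $\mathbb B\subset M$, the lift of $g_m$ to $\mathbb B\times S^3$ differs from $g+g_S$ by $O(m^{-1})$ in every $C^j$ norm. So $\ell=1$ is a scale for $g_m$ with constants independent of $m$, and $\norm{\Ric(g_m)-\lambda g_m}_0=O(m^{-1})$. For the same reason, $P_{g_m}$ acts on the data $(h,u_1,u_2,\varsigma)$ by a differential operator on $M$ whose coefficients converge to those of the operator induced by the product $M\times S^3$. The latter is
\[
(h,u_1,u_2,\varsigma)\longmapsto\big(P_gh,\ \ (\Delta-2\lambda)u_1,\ \ (\Delta+c_0)u_2,\ \ (\nabla^*\nabla+\lambda)\varsigma\big).
\]
Here $c_0\geqslant\lambda$, because $\mathring R=-\lambda/2$ on trace-free tensors of $S^3$. The last entry arises because $\mathring R$ vanishes on mixed tensors and $\nabla^*\nabla\sigma_3=\lambda\sigma_3$.

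The first entry is injective on invariant tensors by Theorem \ref{thm:four}(d). So is the second, since $P_g(ug)=(\Delta u-2\lambda u)g$. The last two are positive. Thus the limiting operator is elliptic and injective on the data \eqref{eq:KK}. Hence the estimate required in Proposition \ref{prop:perturb} holds for $g_m$ and $\cG_m$, with $\Lambda$ independent of $m$ for large $m$.

For large $m$ we obtain a $\cG_m$-invariant metric on $X_m$ with $\Ric=\lambda$. It descends to the closed $7$-manifold $X_m/G_k$, whose fundamental group is $G_k$. For $n\geqslant9$, take the product with the round sphere $S^{n-7}$ of Einstein constant $\lambda$.
\end{proof}

\end{document}
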